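\documentclass[10pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\act}{\curvearrowright}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Rigidity for hyperbolic groups with property (T)]{Measure equivalence and W$^*$-rigidity for hyperbolic groups with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the groups that are measure equivalent to a hyperbolic group with property (T). An icc group $\Gamma$ of this kind is a lattice in a locally compact group $G$ through which all of its couplings factor. The groups measure equivalent to $\Gamma$ are therefore, up to finite kernels, exactly the lattices in $G$. No integrability is assumed. It follows that measure equivalent hyperbolic groups with property (T) are quasi-isometric. Combined with the unique Cartan theorem of Popa and Vaes, this shows that the II$_1$ factor of any free ergodic action of $\Gamma$ has trivial fundamental group, and that it arises only from actions of such lattices.
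\end{abstract}

\maketitle

\section{Introduction}

\emph{Biexactness} entered the theory of II$_1$ factors through Ozawa's proof that the von Neumann algebra of a hyperbolic group is solid \cite{Oza04}. Together with weak amenability, and after \cite{OP10, CS13}, it led to the theorem of Popa and Vaes \cite{PV14}: for every free ergodic probability measure preserving (pmp) action of a non-elementary hyperbolic group, $L^\infty(X)$ is the only Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ up to unitary conjugacy. The notion has since been extended to von Neumann algebras \cite{DKEP23, DP23}. The upgrading methods of Kunnawalkam Elayavalli and Yang \cite{KEY26}, and of \cite{CTY26}, have carried it to graph products and to relatively hyperbolic groups. For the classification of crossed products, results in this direction address the first half of the problem, which is to recover the orbit equivalence relation from the factor. The second half is to recover the group and the action from the equivalence relation.

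The second half is a question about \emph{measure equivalence}. It has been answered for higher rank lattices \cite{Fur99a, Fur99b}, mapping class groups \cite{Kid10} and $\mathrm{Out}(\mathbb F_n)$ \cite{GH21}, among others. For hyperbolic groups one has invariants, such as ratios of $\ell^2$-Betti numbers \cite{Gab02} and biexactness itself \cite{Sak09}, and superrigidity for special actions such as Bernoulli shifts \cite{Ioa11}. As far as we know, the only non-elementary hyperbolic groups whose measure equivalence class has been determined are the lattices in $\mathrm{Sp}(n,1)$ and $F_4^{-20}$, through cocycle superrigidity \cite{CZ94, FH06}. For real hyperbolic lattices there is a rigidity theorem under an integrability hypothesis \cite{BFS13}. These results all start from an ambient Lie group.

In this paper we treat every hyperbolic group with property (T), and the ambient group is produced by the proof. Couplings are recalled in Section \ref{sec: prelims}. Our main result is the following.

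\begin{thm}\label{thm: main}
Let $\Gamma$ be an infinite icc hyperbolic group with property (T). There is a locally compact second countable group $G$, containing $\Gamma$ as a lattice, with the following property. For every countable group $\Lambda$ and every measure equivalence coupling $\Sigma$ of $\Gamma$ with $\Lambda$, there are a homomorphism $\rho:\Lambda\to G$, with finite kernel and with image a lattice, and a measurable map $\Psi:\Sigma\to G$ such that
\[ \Psi(\gamma x g)=\gamma\,\Psi(x)\,\rho(g),\qquad \gamma\in\Gamma,\ g\in\Lambda . \]
In particular, a countable group is measure equivalent to $\Gamma$ if and only if its quotient by some finite normal subgroup is a lattice in $G$.
\end{thm}

The icc hypothesis is harmless, since a non-elementary hyperbolic group becomes icc after division by its largest finite normal subgroup. The group $G$ turns out to be either totally disconnected or a rank one Lie group, and $\Gamma$ is cocompact in it. So measure equivalence remembers the large scale geometry of $\Gamma$, including its boundary and its conformal dimension.

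\begin{corollary}\label{cor: QI}
Let $\Gamma$ and $G$ be as in Theorem \ref{thm: main}, and let $\Lambda$ be measure equivalent to $\Gamma$.
\begin{enumerate}
\item If $\Lambda$ is hyperbolic, then $\Lambda$ is quasi-isometric to $\Gamma$.
\item If the finite subgroups of $\Lambda$ have bounded order, and $\Gamma$ is not commensurable to a lattice in $\mathrm{PSp}(n,1)$ or $F_4^{-20}$, then $\Lambda$ is hyperbolic and quasi-isometric to $\Gamma$.
\item If the quasi-isometry group of $\Gamma$ is countable, then $G$ is discrete, and $\Lambda$ is commensurable to $\Gamma$ up to a finite kernel.
\end{enumerate}
\end{corollary}

Some hypothesis such as property (T) is needed here, because free groups and surface groups are measure equivalent. With \cite{PV14}, the theorem passes to von Neumann algebras.

\begin{corollary}\label{cor: W*}
Let $\Gamma$ and $G$ be as in Theorem \ref{thm: main}, let $\Gamma\act X$ be any free ergodic pmp action, and put $M=L^\infty(X)\rtimes\Gamma$.
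\begin{enumerate}
\item The fundamental group of $M$ is trivial.
\item Suppose that $M^t\cong L^\infty(Y)\rtimes\Lambda$ for a free ergodic pmp action of a countable group $\Lambda$. Then $\Lambda$ is a lattice in $G$ up to a finite kernel, and $t$ depends only on $\Gamma$ and $\Lambda$.
\item In \emph{(2)} the two actions are virtually conjugate, unless $\Gamma\act X$ has a non-atomic quotient $(G/\Delta,\nu)$ with $\Delta$ a lattice and $\nu$ a $\Gamma$-invariant probability measure. In particular, if $G$ is discrete, every free ergodic pmp action of $\Gamma$ is virtually W$^*$-superrigid.
\end{enumerate}
\end{corollary}

When $\Gamma$ has a nonzero $\ell^2$-Betti number, part (1) already follows from \cite{PV14, Gab02}. In general it rests on the fact that every self-coupling of $\Gamma$ has index one, a measured counterpart, for groups with property (T), of Lazarovich's finite index rigidity \cite{Laz23}. We do not verify discreteness of $G$ for any particular group, and our results concern crossed products and not the group factor $L\Gamma$.

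Let us describe the ideas of the proof. Bestvina and Paulin \cite{Bes88, Pau91} showed that a divergent sequence of homomorphisms into a hyperbolic group yields an action on an $\R$-tree, which property (T) forbids. Adams and Spatzier \cite{AS90} proved the corresponding fixed point theorem for cocycles. Our first step is a compactness theorem of this kind for cocycles with no integrability at all, proved by repeatedly halving a scale. Next, biexactness shows that two tame representatives of a cocycle are uniformly close, and an argument in the style of Adams \cite{Ada94} controls the inverse cocycle. It follows that the self-couplings of $\Gamma$, up to a natural equivalence, form a \emph{compact} convex semigroup. Such a semigroup has idempotents. We upgrade an idempotent to a group by adapting the theorem of Kawada and It\^o that idempotent measures are Haar measures \cite{KI40}, and this group is locally compact by the Mackey--Weil theorem. The passage from self-couplings to arbitrary couplings is Furman's argument \cite{Fur99a}, in the form given in \cite{BFS13}.

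The compactness theorem holds for any Kazhdan group and any cocycle, so we state it separately.

\begin{thm}\label{thm: tame}
Let $\Lambda$ be a group with property (T) and finite generating set $S$, and let $\Gamma$ be a non-elementary hyperbolic group. For every $\eps>0$ there is $R>0$ such that every measurable cocycle $\Lambda\times X\to\Gamma$, over any pmp action of $\Lambda$, is cohomologous to a cocycle $c$ for which $\{x:|c(s,x)|>R\}$ has measure at most $\eps$ for all $s\in S$.
\end{thm}

\section{Preliminaries}\label{sec: prelims}

\subsection{Hyperbolic groups and biexactness}
Throughout, $\Gamma$ is a non-elementary hyperbolic group with a left invariant word metric $d$. We write $|\gamma|=d(e,\gamma)$, $B_R=\{\gamma:|\gamma|\le R\}$, and $\overline\Gamma=\Gamma\cup\partial\Gamma$ for the Gromov compactification. We use four standard facts; see \cite{GdlH90} and \cite[Chapter 15]{BO08}.

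\smallskip
\noindent\textbf{(H1)} Any finite subset of $\Gamma$ maps to an $\R$-tree with an additive error in distances that is bounded in terms of its cardinality. On an $\R$-tree the kernel $e^{-d/L}$ is positive definite. Put $K_L(z,w)=e^{-d(z,w)/L}$. By the Cauchy--Schwarz inequality on the tree, for each $N$ there is $C_N$ such that
\begin{equation}\label{eq: CS}
\Big(\sum_{i=1}^N a_iK_L(z,z_i)\Big)^2\le\sum_{i,j=1}^N a_ia_jK_L(z_i,z_j)+\frac{C_N}{L}
\end{equation}
for all $L>0$, all $z,z_1,\dots,z_N\in\Gamma$ and all real $a_i$ with $\sum|a_i|\le2$.

\smallskip
\noindent\textbf{(H2)} The radius of a nonempty finite set $A\subset\Gamma$ is $r(A)=\min_{z\in\Gamma}\max_{w\in A}d(z,w)$, and a minimizing $z$ is a \emph{center}. There is $C_0$ such that, if $z$ and $z'$ are both within $r$ of every point of $A$, then
\[ d(z,z')\le 2(r-r(A))+C_0 . \]
This is the four point inequality, applied to $z$, $z'$, a midpoint between them, and a point of $A$.

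\smallskip
\noindent\textbf{(H3)} There is no $\Gamma$-invariant probability measure on $\partial\Gamma$. The group $\Gamma$ acts properly on the open set $\mathcal T\subset\overline\Gamma{}^3$ of triples in which no point of $\partial\Gamma$ occurs twice.

\smallskip
\noindent\textbf{(H4)} $\Gamma$ is biexact. In particular there is a map $\eta:\Gamma\to\Prob(\Gamma)$ such that $\|\eta(gbh)-g\eta(b)\|_1\to0$ as $b\to\infty$, for all $g,h\in\Gamma$.

\subsection{Property (T)}
Let $\Lambda$ have property (T). We may assume that the finite generating set $S$ is symmetric and contains $e$. Let $\mu$ be the uniform measure on $S$. There is $\beta<1$ such that $\|\pi(\mu)-P_\pi\|\le\beta$ for every unitary representation $\pi$, where $P_\pi$ is the projection onto the invariant vectors. Hence
\begin{equation}\label{eq: T}
\|\xi-P_\pi\xi\|\le(1-\beta)^{-1}\max_{s\in S}\|\pi(s)\xi-\xi\|.
\end{equation}

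\subsection{Couplings and charts}
All measure spaces are standard and $\sigma$-finite, and null sets are ignored. Since the groups are countable, equivariance can always be assumed to hold everywhere on an invariant conull set.

A \emph{$(\Gamma,\Lambda)$-space} is a measure space $(\Omega,m)$ with commuting measure preserving actions of $\Gamma$ on the left and $\Lambda$ on the right, such that the left action is free and has a fundamental domain of measure one. Left invariant functions are random variables on the probability space $\Gamma\backslash\Omega$, on which we write $\P$ and $\E$. The right action preserves $\P$.

A \emph{chart} is a measurable map $p:\Omega\to\Gamma$ with $p(\gamma\omega)=\gamma p(\omega)$. Charts correspond to fundamental domains $\{p=e\}$. A \emph{fractional chart} is a measurable map $\omega\mapsto\nu_\omega\in\Prob(\Gamma)$ with $\nu_{\gamma\omega}=\gamma\nu_\omega$. A chart is identified with the fractional chart $\delta_{p(\omega)}$. For $\alpha,\alpha'\in\Prob(\Gamma)$, let $T_R(\alpha,\alpha')$ be the least mass of $\{(z,w):d(z,w)>R\}$ under a transport plan from $\alpha$ to $\alpha'$.

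\begin{defn}
A fractional chart is \textbf{$(R,\eps)$-tame} if $\E\,T_R(\nu_\omega,\nu_{\omega s})\le\eps$ for all $s\in S$. For a chart this says that $\P\big(d(p(\omega),p(\omega s))>R\big)\le\eps$.
\end{defn}

A cocycle $c:\Lambda\times X\to\Gamma$ gives the $(\Gamma,\Lambda)$-space $\Gamma\times X$, with right action $(\gamma,x)g=(\gamma c(g^{-1},x)^{-1},g^{-1}x)$. Its charts correspond to the cocycles cohomologous to $c$. So Theorem \ref{thm: tame} asserts that every $(\Gamma,\Lambda)$-space has an $(R,\eps)$-tame chart, with $R$ independent of the space.

A $(\Gamma,\Lambda)$-space is a \emph{coupling} if the right action is also free and has a fundamental domain of finite measure. This measure is the \emph{index}. The two groups are \emph{measure equivalent} if a coupling exists, and a \emph{self-coupling} is a coupling with $\Lambda=\Gamma$. These notions make sense for arbitrary countable groups. A \emph{right chart} is a measurable map $q:\Omega\to\Lambda$ with $q(\omega g)=q(\omega)g$. Exchanging the two actions by means of inversion, and rescaling $m$, gives the \emph{flip} $\check\Omega$. It has the inverse index, and $\omega\mapsto q(\omega)^{-1}$ is a chart for it.

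The \emph{composition} $\Omega*\Omega'$ of two couplings is the quotient of $\Omega\times\Omega'$ obtained by identifying $(\omega g,\omega')$ with $(\omega,g\omega')$. As a measure space it is $\Omega\times\{p'=e\}$, or equally $\{q=e\}\times\Omega'$. Indices multiply, and a chart and a right chart are given by
\begin{equation}\label{eq: composition}
[\omega,\omega']\mapsto p(\omega\,p'(\omega')),\qquad[\omega,\omega']\mapsto q'(q(\omega)\,\omega').
\end{equation}
A \emph{convex combination} $\sum t_i\Omega_i$ is the disjoint union with measures scaled by the $t_i$. A \emph{factor map} is an equivariant measure preserving map. Two couplings are \emph{equivalent}, written $\Omega\sim\Omega'$, if they are factors of a common coupling. Fiber products show that $\sim$ is an equivalence relation. It is compatible with composition and with convex combinations.

\section{Taming cocycles}

\subsection{Halving the scale}
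In this subsection and the next, $\Lambda$ is an infinite group with property (T). For finite $\Lambda$, Theorem \ref{thm: tame} holds by the same proof.

\begin{lemma}\label{lem: halving}
Let $0<\eps\le(1-\beta)^2/80$. There is $R_0$ with the following property. If $\Lambda$ acts ergodically on $\Gamma\backslash\Omega$, and $\Omega$ has an $(R,\eps)$-tame chart with $R\ge R_0$, then $\Omega$ has an $(R/2,\eps)$-tame chart.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples $(\Omega_n,p_n,R_n)$ with $R_n\to\infty$. We mostly drop the index $n$, and limits are taken as $n\to\infty$. Put $L=R/\eps$ and $K=K_L$.

\emph{Step 1: a positive definite function.} Let $\varphi_n(g)=\E\,K(p(\omega),p(\omega g))$. Since $\P$ is invariant,
\[ \E\,K(p(\omega g),p(\omega h))=\varphi_n(g^{-1}h). \]
Along a subsequence, $\varphi_n\to\varphi$ pointwise. By \eqref{eq: CS} the function $\varphi$ is positive definite, so $\varphi(g)=\langle\pi(g)\xi,\xi\rangle$ for a unitary representation $\pi$ and a unit vector $\xi$. Tameness gives $\varphi(s)\ge(1-\eps)e^{-\eps}\ge1-2\eps$ for $s\in S$. By \eqref{eq: T}, $\|P_\pi\xi\|^2\ge1-4\eps(1-\beta)^{-2}\ge0.95$.

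\emph{Step 2: an almost invariant function on $\Gamma$.} For $k\ge1$ put
\[ F_\omega(z)=\sum_{g}\mu^{*k}(g)\,K(z,p(\omega g)),\qquad D_s(\omega)=\sup_{z\in\Gamma}|F_\omega(z)-F_{\omega s}(z)|. \]
Then $F_\omega\in c_0(\Gamma)$ and $F_{\gamma\omega}(\gamma z)=F_\omega(z)$. Apply \eqref{eq: CS} to the points $p(\omega g)$ with the coefficients $a=\mu^{*k}-\delta_s*\mu^{*k}$. For fixed $k$ we obtain
\[ \limsup_n\E D_s^2\le\sum_{g,h}a(g)a(h)\varphi(g^{-1}h)=\|(1-\pi(s))\pi(\mu)^k\xi\|^2\le4\beta^{2k}. \]
Also $\E F_\omega(p(\omega))\to\langle\pi(\mu)^k\xi,\xi\rangle$. So we may let $k=k_n\to\infty$ so slowly that $\E D_s^2\to0$ for all $s\in S$ and $\E F_\omega(p(\omega))\to\|P_\pi\xi\|^2$.

The random variable $H(\omega)=\max_zF_\omega(z)$ satisfies $|H(\omega)-H(\omega s)|\le D_s(\omega)$. By ergodicity and \eqref{eq: T}, $\|H-\E H\|_2\to0$, while $\liminf\E H\ge0.95$. Hence there are numbers $\theta=\theta_n\to0$ such that the event
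\[ \mathcal G=\{H\ge0.9\ \text{ and }\ D_s\le\theta\text{ for all }s\in S\} \]
has probability tending to one.

\emph{Step 3: the new chart.} Put $A_\omega(t)=\{z:F_\omega(z)\ge t\}$ and $r_\omega(t)=r(A_\omega(t))$. For any $z,z_0,w$, one of $z,z_0$ is at distance at least $d(z,z_0)/2$ from $w$. Therefore
\[ F_\omega(z)+F_\omega(z_0)\le1+e^{-d(z,z_0)/2L}. \]
For $\omega\in\mathcal G$, take $z_0$ with $F_\omega(z_0)\ge0.9$. The inequality shows that $A_\omega(1/3)$ lies within $3L$ of $z_0$. So $r_\omega$ is a nonincreasing function from $[1/3,0.9]$ to $[0,3L]$, and for large $n$
\[ \int_{0.4}^{0.8}\big(r_\omega(t-\theta)-r_\omega(t+\theta)\big)\,dt\le6\theta L. \]
Fix $t=t_n\in[0.4,0.8]$ with $\E\big[1_{\mathcal G}\,(r_\omega(t-\theta)-r_\omega(t+\theta))\big]\le15\theta L$.

Let $p'(\omega)$ be a center of $A_\omega(t)$ when this set is nonempty, and let $p'(\omega)=p(\omega)$ otherwise. We make a measurable choice on $\{p=e\}$ and extend it equivariantly, so that $p'$ is a chart. For $\omega\in\mathcal G$ and $s\in S$, both $A_\omega(t)$ and $A_{\omega s}(t)$ lie between $A_\omega(t+\theta)$ and $A_\omega(t-\theta)$. Thus $p'(\omega)$ and $p'(\omega s)$ are both within $r_\omega(t-\theta)$ of every point of $A_\omega(t+\theta)$. By (H2),
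\[ \E\big[1_{\mathcal G}\,d(p'(\omega),p'(\omega s))\big]\le30\theta L+C_0=o(R). \]
So $\P\big(d(p'(\omega),p'(\omega s))>R/2\big)\to0$, and $p'$ is $(R/2,\eps)$-tame for large $n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: tame}]
We may assume that $\eps$ is as in Lemma \ref{lem: halving}. Any chart is $(R,\eps)$-tame for some $R$. In the ergodic case, finitely many applications of the lemma therefore produce an $(R_0,\eps)$-tame chart.

In general, use a countable algebra generating the Borel sets of $\Gamma\backslash\Omega$ to build a sequence of Borel charts that is dense, for convergence in probability, on every ergodic component. On each component one of these charts is $(R_0,2\eps)$-tame. Choosing the first such chart on each component gives an $(R_0,2\eps)$-tame chart of $\Omega$.
\end{proof}

\subsection{Comparing charts via biexactness}

\begin{lemma}\label{lem: comparison}
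There is a constant $C$ such that for all $R,\eps>0$ there is $R'$ with the following property. If $\Omega$ is a coupling of $\Gamma$ with $\Lambda$, $p$ is an $(R,\eps)$-tame chart and $\nu$ is an $(R,\eps)$-tame fractional chart, then
\[ \E\,\nu_\omega\big(\{z:d(z,p(\omega))>R'\}\big)\le C\eps. \]
\end{lemma}

\begin{proof}
By (H4), choose $R_1$ such that $\|\eta(gbh)-g\eta(b)\|_1\le\eps$ whenever $g,h\in B_R$ and $|b|>R_1$. Put $R'=R_1+R/\eps$ and
\[ \zeta(x,y)=\min\Big\{1,\frac\eps R\,\big(d(x,y)-R_1\big)_+\Big\}\;x\,\eta(x^{-1}y)\in\ell^1(\Gamma). \]
The map $\zeta$ is equivariant, and $\|\zeta(x,y)\|_1=1$ when $d(x,y)>R'$. Moreover $\|\zeta(x,y)-\zeta(x',y')\|_1\le3\eps$ when $d(x,x'),d(y,y')\le R$. Let $\sigma_\omega=\sum_y\nu_\omega(y)\,\zeta(p(\omega),y)$. By tameness, $\E\|\sigma_\omega-\sigma_{\omega s}\|_1\le7\eps$ for $s\in S$.

The function $v(\omega)=\sigma_\omega(e)$ on $\Omega$ satisfies $v(\gamma^{-1}\omega)=\sigma_\omega(\gamma)$. Hence $\|v\|_1=\E\|\sigma_\omega\|_1$ and $\|v(\cdot\,s)-v\|_1\le7\eps$. Since $\Lambda$ is nonamenable, there is $C'$ such that $\|w\|_1\le C'\sum_{s\in S}\|w(\cdot\,s)-w\|_1$ for all $w\in\ell^1(\Lambda)$. The same inequality holds on $L^1(\Omega)$, because the right action has a fundamental domain. So $\E\|\sigma_\omega\|_1\le7C'|S|\eps$, and this proves the lemma.
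\end{proof}

\begin{prop}\label{prop: good}
There is a function $\epsilon(R)$, tending to $0$ as $R\to\infty$, such that every coupling of $\Gamma$ with $\Lambda$ has a chart which is $(R,\epsilon(R))$-tame for all $R$.
\end{prop}

\begin{proof}
By Theorem \ref{thm: tame} there are $(R_n,2^{-n})$-tame charts $p_n$, with $R_n$ independent of $\Omega$. We construct $(\tilde R_n,2^{-n})$-tame charts $\tilde p_n$, starting from $\tilde p_1=p_1$. Given $\tilde p_n$, Lemma \ref{lem: comparison} provides $R'$, depending only on $\tilde R_n$, $R_{n+1}$ and $n$, such that $\P(d(\tilde p_n,p_{n+1})>R')\le C2^{-n}$. Let $\tilde p_{n+1}=\tilde p_n$ where $d(\tilde p_n,p_{n+1})\le R'$, and let $\tilde p_{n+1}=p_{n+1}$ elsewhere. This chart is everywhere within $R'$ of $p_{n+1}$, so we may take $\tilde R_{n+1}=R_{n+1}+2R'$.

Almost surely $\tilde p_n$ is eventually constant, and its limit $p$ satisfies $\P(p\ne\tilde p_n)\le2C2^{-n}$. So $p$ is $(\tilde R_n,(1+4C)2^{-n})$-tame for every $n$, and the $\tilde R_n$ do not depend on $\Omega$.
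\end{proof}

\subsection{The two charts of a self-coupling}
From now on $\Gamma$ is as in Theorem \ref{thm: main}, and $S$ is a generating set of $\Gamma$. A chart of a self-coupling is \emph{good} if it is as in Proposition \ref{prop: good}. A right chart $q$ is good if $q^{-1}$ is a good chart of the flip. Every self-coupling has good charts on both sides. We show that the two fundamental domains are then uniformly close.

\begin{prop}\label{prop: two sided}
There is a function $\epsilon'(R)$, tending to $0$ as $R\to\infty$, such that for every self-coupling of index at most one, with a good chart $p$ and a good right chart $q$,
\[ m(\{p=e,\ |q|>R\})\le\epsilon'(R). \]
\end{prop}

\begin{proof}
Let $Y=\{q=e\}$, so that $m(Y)\le1$. Fix a probability measure $a$ on $\Gamma$ proportional to $e^{-A|\gamma|}$, with $A$ large, and put
\[ \sigma_\omega=\sum_{\gamma}a(\gamma)\,\delta_{q(\gamma\omega)^{-1}}\in\Prob(\Gamma). \]
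Then
\begin{equation}\label{eq: sigma}
\sigma_{\omega g}=g^{-1}\sigma_\omega,\qquad e^{-A|\gamma|}\sigma_\omega\le\sigma_{\gamma\omega}\le e^{A|\gamma|}\sigma_\omega .
\end{equation}
As $q$ is good, $\int_Y\sigma_y(\Gamma\setminus B_r)\,dm(y)\to0$ when $r\to\infty$, uniformly over the couplings under consideration.

Let $0\le\psi\in C_c(\mathcal T)$. By (H3), the function $\psi_R=\sum_{|g|>R}\psi(g^{-1}\,\cdot\,)$ is bounded independently of $R$. For each $r$ it vanishes on $B_r^3$ once $R$ is large. Therefore
\begin{equation}\label{eq: escape}
\int_{\{|q|>R\}}\sigma_\omega^{\otimes3}(\psi)\,dm(\omega)=\int_Y\sigma_y^{\otimes3}(\psi_R)\,dm(y)\longrightarrow0\qquad(R\to\infty),
\end{equation}
again uniformly over the couplings.

Suppose that the proposition fails. Then there are $c>0$ and couplings $\Omega_n$ in which $\{p=e,\ |q|>n\}$ has measure at least $c$. Let $\chi$ be the indicator function of the corresponding event in $\Gamma\backslash\Omega_n$, and let $\bar\sigma_\omega=\sigma_{p(\omega)^{-1}\omega}$. The random variables $\chi(\omega)$ and $(\bar\sigma_{\omega s})_{s\in S}$ take values in the compact space $\{0,1\}\times\Prob(\overline\Gamma)^S$. Pass to a limit $(\chi,(\tau_s)_{s\in S})$ in distribution, and write $\tau=\tau_e$.

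All the $\tau_s$ have the same law. By \eqref{eq: sigma} and since $p$ is good, the closed condition
\[ e^{-AR}s^{-1}\tau\le\tau_s\le e^{AR}s^{-1}\tau \]
holds with probability at least $1-\epsilon(R)$. So $\tau_s$ and $s^{-1}\tau$ almost surely have the same support. By \eqref{eq: escape}, $\E[\chi\,\tau^{\otimes3}(\psi)]=0$ for every $\psi$. Thus, with probability at least $c$, we have $\tau^{\otimes3}(\mathcal T)=0$, which means that the support of $\tau$ consists of one or two points of $\partial\Gamma$.

Let $U(\tau)$ be the uniform measure on the support of $\tau$ when the support is of this form, and let $U(\tau)=0$ otherwise. Then $U(\tau_s)=s^{-1}U(\tau)$. Hence $\E\,U(\tau)$ is a nonzero finite $\Gamma$-invariant measure on $\partial\Gamma$, contradicting (H3).
\end{proof}

\begin{corollary}\label{cor: index}
Every self-coupling of $\Gamma$ has index one.
\end{corollary}

\begin{proof}
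Fix $R$ with $\epsilon'(R)\le1/2$. If the index $\kappa$ is at most one, then $1/2\le m(\{|q|\le R\})=|B_R|\,\kappa$. The $k$-fold composition has index $\kappa^k$ and obeys the same bound, so $\kappa=1$. If $\kappa\ge1$, apply this to the flip.
\end{proof}

\section{Upgrading couplings to a locally compact group}

In this section, coupling means self-coupling of $\Gamma$.

\subsection{Reduced couplings}

\begin{lemma}\label{lem: reduced}
Each equivalence class of couplings contains a coupling $Z$ such that every coupling in the class has exactly one factor map onto $Z$.
\end{lemma}

We call such a $Z$ \emph{reduced}.

\begin{proof}
Choose an increasing unbounded function $\phi$ on the nonnegative integers with $\phi(0)=0$ and $\sum_R(\phi(R+1)-\phi(R))\,\epsilon(R)<\infty$. Let $W(\alpha,\alpha')$ be the optimal transport cost on $\Prob(\Gamma)$ for the cost function $\phi\circ d$. It is convex and lower semicontinuous for the $\ell^1$-norm. We identify a fractional chart $\nu$ of $\Omega$ with the function $u(\omega)=\nu_\omega(e)$, which has integral one, and we put
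\[ \mathcal E(u)=\|u\|_2^2+\sum_{s\in S}\E\,W(\nu_\omega,\nu_{\omega s}). \]
A good chart $p$ has finite energy.

We claim that $\mathcal E$ has a unique minimizer $u_\Omega$. By convexity and the parallelogram law, any minimizing sequence $u_n$ is Cauchy in $L^2(\Omega)$. A subsequence converges almost everywhere to some $u$. Since $T_R\le W/\phi(R)$, for each $\eps$ there is an $R$ such that $p$ and all the $u_n$ are $(R,\eps)$-tame. By Lemma \ref{lem: comparison} no mass escapes to infinity, so $u$ is a fractional chart. It is a minimizer by Fatou's lemma, and it is unique by strict convexity.

Let $\pi:\Omega'\to\Omega$ be a factor map. Composition with $\pi$ preserves the energy. Conditional expectation onto $\Omega$ takes fractional charts to fractional charts, and by Jensen's inequality it does not increase the energy. By uniqueness, $u_{\Omega'}=u_\Omega\circ\pi$. So the equivariant maps
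\[ \Theta_\Omega:\Omega\to[0,1]^{\Gamma\times\Gamma},\qquad\Theta_\Omega(\omega)=\big(u_\Omega(\gamma^{-1}\omega g)\big)_{\gamma,g}, \]
satisfy $\Theta_{\Omega'}=\Theta_\Omega\circ\pi$. Let $Z$ be $[0,1]^{\Gamma\times\Gamma}$ with the image measure. It depends only on the class of $\Omega$.

We check that $Z$ is a coupling. For almost every $\omega$, the function $\gamma\mapsto u_\Omega(\gamma^{-1}\omega)$ is a probability vector. The functions $g\mapsto u_\Omega(\gamma^{-1}\omega g)$ are summable, and they are not all zero. A nonzero summable function attains its maximum on a finite set. So both actions on $Z$ have finite stabilizers and admit Borel transversals. The left stabilizer of $\Theta_\Omega(\omega)$ is a function on the probability space $\Omega/\Gamma$. Its law is a conjugation invariant probability measure on the countable set of finite subgroups of $\Gamma$. As $\Gamma$ is icc, this stabilizer is almost surely trivial. The same argument applies on the right. Fundamental domains in $Z$ pull back to fundamental domains in $\Omega$, so they have measure one.

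Finally, $\Theta_\Omega=\Theta_Z\circ\Theta_\Omega$ shows that $\Theta_Z$ is the identity. Hence any factor map $\pi:\Omega'\to Z$ equals $\Theta_Z\circ\pi=\Theta_{\Omega'}$.
\end{proof}

\subsection{The compact semigroup of couplings}

\begin{lemma}\label{lem: compact}
The set $\mathcal S$ of equivalence classes of couplings has a compact metrizable topology in which composition and the map $(t,a,b)\mapsto ta+(1-t)b$ are jointly continuous.
\end{lemma}

\begin{proof}
We encode couplings as measures on a space of maps, as with Monod's randomorphisms \cite{Mon06}. Let $\mathsf W=\Gamma^\Gamma\times\Gamma^\Gamma$, with the actions
\[ \gamma(P,Q)g=\big(\gamma P(g\,\cdot\,),\ Q(\,\cdot\,\gamma)g\big). \]
The maps $P(e)$ and $Q(e)$ are a chart and a right chart. Let $\mathcal L$ be the set of invariant measures that make $\mathsf W$ a coupling. We give it the topology of weak convergence of the restrictions to $\mathsf W_e=\{P(e)=e\}$. A coupling $\Omega$ with charts $p,q$ has a factor in $\mathcal L$, through the map $\omega\mapsto(p(\omega\,\cdot\,),q(\,\cdot\,\omega))$. By \eqref{eq: composition}, composition is induced by the continuous map
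\[ \big((P,Q),(P',Q')\big)\mapsto(P\circ P',\,Q'\circ Q),\qquad \mathsf W_e\times\mathsf W_e\to\mathsf W_e. \]
It therefore gives a continuous operation on $\mathcal L$.

Let $\mathcal K\subset\mathcal L$ be the convex set of measures for which both charts are good. It meets every equivalence class. We claim that it is compact. On $\mathsf W_e$ each coordinate $P(g)$ is tight, uniformly over $\mathcal K$, because the left chart is good. By Proposition \ref{prop: two sided}, all but $\epsilon'(R)$ of $\mathsf W_e$ is covered by $|B_R|$ right translates of $\{Q(e)=e\}$. Since the right chart is good, each coordinate $Q(\gamma)$ is then uniformly tight as well. By Prokhorov's theorem, every sequence in $\mathcal K$ has a subsequence converging weakly on $\mathsf W_e$. Extend the limit $m$ to $\mathsf W$ by left invariance. Right invariance means invariance under the homeomorphisms $w\mapsto P(g)^{-1}wg$ of $\mathsf W_e$, so it passes to the limit. Fatou's lemma gives
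\[ m(\{Q(e)=e\})=\sum_\gamma m(\{P(e)=e,\ Q(\gamma)=e\})\le1. \]
Thus $m\in\mathcal L$, and its index is one by Corollary \ref{cor: index}. Fatou's lemma also shows that both charts remain good. This proves the claim.

Next we show that $\sim$ is closed on $\mathcal L$. Let $m_n\to m$ and $m_n'\to m'$ with $m_n\sim m_n'$. A common extension gives an invariant measure $m_n''$ on $\mathsf W\times\mathsf W$ with marginals $m_n$ and $m'_n$. Since the two sequences converge, for each $\eps$ there is an $R$ such that all the charts $P(e)$ and $P'(e)$ are $(R,\eps)$-tame. By Lemma \ref{lem: comparison}, $P'(e)$ is uniformly tight on $\mathsf W_e\times\mathsf W$. Hence the restrictions of the $m''_n$ to $\mathsf W_e\times\mathsf W$ form a tight sequence. As before, a limit point defines an invariant measure $m''$, with first marginal $m$. Its second marginal is at most $m'$ by Fatou's lemma. That marginal gives mass one to $\mathsf W_e$, since all left fundamental domains have the same measure, and so it equals $m'$. Thus $m\sim m'$.

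It follows that $\mathcal S=\mathcal K/\!\sim$ is compact and metrizable, and that the quotient map $\mathcal L\to\mathcal S$ is continuous. The operations on $\mathcal S$ are continuous because those on $\mathcal L$ are and $\mathcal K$ is compact.
\end{proof}

\begin{lemma}\label{lem: idempotent}
For every coupling $\Omega$ there is a reduced coupling $Z$ with $\Omega*Z\sim Z$ and $Z*Z\sim Z$.
\end{lemma}

\begin{proof}
Let $a\in\mathcal S$ be the class of $\Omega$, and let $z$ be a limit point of $a_n=\frac1n\sum_{k=1}^na^k$. The identity
\[ \tfrac1{n+1}\,a+\tfrac n{n+1}\,aa_n=\tfrac n{n+1}\,a_n+\tfrac1{n+1}\,a^{n+1} \]
gives $az=z$. Then $a_nz=z$ for all $n$, and so $zz=z$. Take the reduced coupling in the class $z$.
\end{proof}

\subsection{Idempotent couplings are groups}

\begin{lemma}\label{lem: KI}
Let $(Z,m)$ be a reduced coupling with $Z*Z\sim Z$. For any coupling $\Omega$ with $\Omega*Z\sim Z$, denote the factor map $\Omega*Z\to Z$ by $[\omega,y]\mapsto L_\omega(y)$. Then almost every $L_\omega$ is a measure preserving automorphism of $Z$, and $L_\omega L_x=L_{L_\omega(x)}$ for almost every $(\omega,x)\in\Omega\times Z$.
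\end{lemma}

\begin{proof}
By construction,
\begin{equation}\label{eq: L}
L_{\gamma\omega g}(yh)=\gamma\,L_\omega(gy)\,h.
\end{equation}
Both $L_\omega(L_x(y))$ and $L_{L_\omega(x)}(y)$ define factor maps $\Omega*Z*Z\to Z$. Since $Z$ is reduced, they agree almost everywhere.

\emph{Step 1: cancellation.} Let $\Omega'=(\Gamma\backslash\Omega)\times Z$, with the actions $g\cdot(\omega,y)\cdot h=(\omega g^{-1},gyh)$. This is a coupling, and $(\omega,y)\mapsto y$ is a factor map onto $Z$. Let $\Omega''$ be the quotient of $\Omega\times Z$ by the diagonal left action, with the actions $g\cdot(\omega,z)\cdot h=(\omega g^{-1},zh)$. By \eqref{eq: L}, the formula $j(\omega,y)=(\omega,L_\omega(y))$ defines an equivariant map $\Omega'\to\Omega''$. We give $\Omega''$ the image measure.

Let $p,q$ denote charts and right charts of $\Omega$ and of $Z$. Then
\[ (\omega,z)\mapsto q(p(z)^{-1}\omega)^{-1}\qquad\text{and}\qquad(\omega,z)\mapsto q(p(\omega)^{-1}z) \]
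are a chart and a right chart of $\Omega''$. So $\Omega''$ is a coupling, and it is a factor of $\Omega'$. It therefore has a factor map $(\omega,z)\mapsto J_\omega(z)$ onto $Z$. By uniqueness of the factor map $\Omega'\to Z$,
\[ J_\omega(L_\omega(y))=y\qquad\text{for almost every }(\omega,y). \]

\emph{Step 2: invariance.} Let $\bar m$ be the probability measure on $Z/\Gamma$, and let $Y\subset Z$ be a right fundamental domain. The maps $L_\omega$ and $J_\omega$ commute with the right action, so they induce maps of $Z/\Gamma$. Put $\xi_\omega=(L_\omega)_*\bar m$. By \eqref{eq: L}, $\xi_{\omega g}=\xi_\omega$.

Consider first $\Omega=Z$. Since $Z*Z\to Z$ preserves the measure, the map $(x,y)\mapsto L_x(y)\Gamma$ takes the measure $m\times m$ on $Y\times Y$ to $\bar m$. In particular $\int_Y\xi_y\,dm(y)=\bar m$. Associativity gives $\xi_{L_x(y)}=(L_x)_*\xi_y$ almost everywhere, and hence
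\[ \int_Y\xi_{L_x(y)}\,dm(y)=(L_x)_*\bar m=\xi_x. \]
For a Borel set $E\subset Z/\Gamma$, put $f(x)=\xi_x(E)$. On $Y\times Y$, the function $f(x)$ is the conditional expectation of $f(L_x(y))$ given $x$, and the two functions have the same $L^2$-norm. So they are equal. Letting $E$ run through a countable generating algebra, we get
\[ (L_x)_*\xi_y=\xi_x=(L_x)_*\bar m\qquad\text{for almost every }(x,y). \]
For almost every $x$, the map $J_xL_x$ is the identity $\bar m$-almost everywhere. Since $\int_Y\xi_y\,dm(y)=\bar m$, it is also the identity $\xi_y$-almost everywhere for almost every $y$. Applying $J_x$ to the last display gives $\xi_y=\bar m$ for almost every $y\in Z$.

For general $\Omega$ we now have $\xi_\omega=(L_\omega)_*\xi_y=\xi_{L_\omega(y)}=\bar m$ almost everywhere. So $L_\omega$ preserves $m$. It has the left inverse $J_\omega$, and is therefore an automorphism.
\end{proof}

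\begin{thm}\label{thm: taut}
There is a locally compact second countable group $G$, containing $\Gamma$ as a lattice, such that:
\begin{enumerate}
\item the only probability measure on $G$ invariant under conjugation by $\Gamma$ is $\delta_e$;
\item every self-coupling $\Omega$ of $\Gamma$ has a unique measurable map $\Phi:\Omega\to G$ with $\Phi(\gamma\omega g)=\gamma\,\Phi(\omega)\,g$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose couplings $\Omega_1,\Omega_2,\dots$ whose classes are dense in $\mathcal S$. Apply Lemma \ref{lem: idempotent} to $\sum_i2^{-i}\Omega_i$ to obtain $(Z,m)$. By Lemma \ref{lem: KI}, $L_\omega$ preserves $m$ for almost every $\omega\in\Omega_i$. So $L$ restricts to a factor map $\Omega_i*Z\to Z$, and $\Omega_i*Z\sim Z$ for every $i$. By density and Lemma \ref{lem: compact}, $\Omega*Z\sim Z$ for every coupling $\Omega$. Thus Lemma \ref{lem: KI} applies to all couplings.

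Let $\mathcal A$ be the Polish group of measure preserving automorphisms of $Z$ that commute with the right action, with the weak topology. The left action embeds $\Gamma$ in $\mathcal A$. It is a discrete subgroup, because it has a fundamental domain of finite measure. For each coupling $\Omega$ the map $\omega\mapsto L_\omega\in\mathcal A$ is measurable, and \eqref{eq: L} says that $L_{\gamma\omega g}=\gamma L_\omega g$.

Let $\hat m$ be the image of $m$ under $L:Z\to\mathcal A$. Every point of $\mathcal A$ has a neighborhood $V$ whose left $\Gamma$-translates are disjoint. Then $L^{-1}(V)$ also has disjoint left translates, so $\hat m(V)\le1$. Thus $\hat m$ is locally finite. Define
\[ G=\{a\in\mathcal A:\ a\hat m=\hat m\}. \]
This subgroup is closed. Indeed, if $a_n\in G$ and $a_n\to a$, then Fatou's lemma gives $\hat m(a^{\pm1}O)\le\hat m(O)$ for every open set $O$. So equality holds, and a locally finite measure on a Polish space is determined by its values on open sets.

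The group $G$ contains $\Gamma$. For every coupling $\Omega$ it contains almost every $L_\omega$, because $L_\omega L_x=L_{L_\omega(x)}$ and $L_\omega$ preserves $m$. Taking $\Omega=Z$, we see that $\hat m$ is concentrated on $G$. So $G$ is a Polish group with a nonzero $\sigma$-finite left invariant Borel measure. By the Mackey--Weil theorem \cite[Theorem 7.1]{Mac57}, $G$ is locally compact and $\hat m$ is a left Haar measure. The measure $\hat m$ is right $\Gamma$-invariant. The measure it induces on $G/\Gamma$ is the image of $\bar m$, which is finite. Hence $\Gamma$ is a lattice, and $\Phi(\omega)=L_\omega$ gives the existence in (2).

For (1), let $\nu$ be such a measure. Then $(G\times Z,\nu\times m)$ is a coupling for the actions $\gamma(a,y)g=(\gamma a\gamma^{-1},\gamma yg)$. Both $(a,y)\mapsto y$ and $(a,y)\mapsto a(y)$ are factor maps onto $Z$. They agree because $Z$ is reduced, so $\nu=\delta_e$.

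Finally, if $\Phi$ and $\Phi'$ are two maps as in (2), then $\Phi'\Phi^{-1}$ is a function on the probability space $\Omega/\Gamma$. Its law is invariant under conjugation by $\Gamma$, so $\Phi'=\Phi$ by (1).
\end{proof}

\section{Application to measure equivalence and crossed products}

\subsection{Arbitrary couplings}
The following argument is that of \cite{Fur99a} and \cite[Section 2]{BFS13}. We include it for completeness.

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $G$ be as in Theorem \ref{thm: taut}, and let $\Sigma$ be a coupling of $\Gamma$ with $\Lambda$. The theorem, applied to $\Sigma*\check\Sigma$, gives a measurable map $F:\Sigma\times\Sigma\to G$ with
\[ F(\gamma xg,\gamma'yg)=\gamma\,F(x,y)\,\gamma'^{-1}. \]
Divide $\Sigma^3$ by the diagonal action of $\Lambda$ and by the action of $\Gamma$ on the middle coordinate. After scaling the measure, the quotient is a self-coupling of $\Gamma$ for the actions on the outer coordinates. Both $F(x,y)F(y,z)$ and $F(x,z)$ are equivariant maps from it to $G$, so they agree almost everywhere.

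Fix a typical $z$ and put $\Psi(x)=F(x,z)$. Then $\Psi(\gamma x)=\gamma\Psi(x)$, and $F(x,y)=\Psi(x)\Psi(y)^{-1}$ almost everywhere. Since $F(xg,yg)=F(x,y)$, the element $\rho(g)=\Psi(x)^{-1}\Psi(xg)$ is almost everywhere independent of $x$. So $\rho$ is a homomorphism, and $\Psi$ has the required equivariance.

As $\Gamma$ is discrete in $G$ and has a fundamental domain of finite measure in $\Sigma$, the preimage under $\Psi$ of any compact set has finite measure. Take a set $E\subset\Sigma$ of positive measure whose right translates are disjoint and whose image under $\Psi$ is relatively compact. For a compact set $C\subset G$, the sets $Eg$ with $\rho(g)\in C$ all lie in one set of finite measure. So there are finitely many such $g$. Thus $\rho$ has finite kernel and discrete image.

The map $\Psi$ takes the finite measure on $\Sigma/\Lambda$ to a finite $\Gamma$-invariant measure $\nu$ on $G/\rho(\Lambda)$. Then $\int_{G/\Gamma}a\nu\,da$ is a finite $G$-invariant measure, so $\rho(\Lambda)$ is a lattice. Conversely, lattices in $G$ are measure equivalent to $\Gamma$, and so are their extensions with finite kernel.
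\end{proof}

\subsection{The structure of $G$}
We use the following case of \cite[Theorem A]{BFS20}. Suppose that a non-elementary hyperbolic group is a lattice in a locally compact second countable group. After passing to an open subgroup of finite index and dividing by a compact normal subgroup, this lattice embedding becomes one of the following:
\begin{itemize}
\item an irreducible lattice in a connected center-free semisimple Lie group without compact factors;
\item an $S$-arithmetic lattice embedding with both archimedean and non-archimedean noncompact factors;
\item a lattice in a totally disconnected group.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{cor: QI}]
If a compact subgroup of $G$ is normalized by a finite index subgroup of $\Gamma$, then the average of the Haar measures of its $\Gamma$-conjugates is conjugation invariant. By Theorem \ref{thm: taut}(1), that compact subgroup is trivial. Since $\Gamma$ does not contain $\Z^2$, the $S$-arithmetic and higher rank cases do not occur. So either $G$ is totally disconnected, or its identity component has finite index and is a simple Lie group of rank one. In the second case, property (T) forces this component to be $\mathrm{PSp}(n,1)$ with $n\ge2$, or $F_4^{-20}$.

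In these Lie groups, non-uniform lattices contain $\Z^2$. In a totally disconnected group, let $\Delta$ be a lattice and $U$ a compact open subgroup. The covolume of $\Delta$ is proportional to
\[ \sum_{a\in\Delta\backslash G/U}|\Delta\cap aUa^{-1}|^{-1}. \]
So $\Delta$ is cocompact when its finite subgroups have bounded order. It follows that in both cases every hyperbolic lattice in $G$ is cocompact. Cocompact lattices in the same group are quasi-isometric, so (1) and (2) follow from Theorem \ref{thm: main}.

For (3), note that $G$ acts properly and cocompactly by isometries on a proper geodesic space quasi-isometric to $\Gamma$, namely a Cayley--Abels graph or a symmetric space. The kernel of the resulting homomorphism from $G$ to the quasi-isometry group of $\Gamma$ fixes $\partial\Gamma$ pointwise. It is therefore compact, and hence trivial. So $G$ is countable, and thus discrete. Its lattices are its subgroups of finite index.
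\end{proof}

\subsection{Crossed products}

\begin{proof}[Proof of Corollary \ref{cor: W*}]
Suppose that $M^t\cong L^\infty(Y)\rtimes\Lambda$. By the uniqueness of the Cartan subalgebra of $M$ \cite[Theorem 1.1]{PV14}, the two actions are stably orbit equivalent with compression constant $t$. By \cite[Section 3]{Fur99b}, there is a coupling $\Sigma$ of index $1/t$ with $\Sigma/\Lambda\cong X$ and $\Gamma\backslash\Sigma\cong Y$.

Taking $\Lambda\act Y$ to be $\Gamma\act X$, Corollary \ref{cor: index} gives $t=1$. This proves (1). If $\Sigma_1$ and $\Sigma_2$ are two couplings of $\Gamma$ with the same group $\Lambda$, then $\Sigma_1*\check\Sigma_2$ has index one, so $\Sigma_1$ and $\Sigma_2$ have equal indices. With Theorem \ref{thm: main}, this proves (2).

For (3), the map $\Psi$ induces a $\Gamma$-equivariant map $X\to G/\rho(\Lambda)$. By ergodicity, the image measure is either non-atomic or carried by a finite orbit. In the second case, translate $\Psi$ on the right and conjugate $\rho$ so that $\Sigma_0=\Psi^{-1}(e)$ has positive measure. Put $\Lambda_0=\rho^{-1}(\Gamma)$ and $\Gamma_0=\rho(\Lambda_0)$. The group $\Lambda_0$ acts on $\Sigma_0$ by $x\mapsto\rho(g)xg^{-1}$. The projections of $\Sigma$ to $Y$ and to $X$ show that $\Lambda\act Y$ is induced from $\Lambda_0\act\Sigma_0$, and that $\Gamma\act X$ is induced from $\Gamma_0\act\Sigma_0/\ker\rho$. Both subgroups have finite index, since $X$ and $Y$ have finite measure. This is a virtual conjugacy. If $G$ is discrete, then $G/\rho(\Lambda)$ is finite and the first case cannot occur.
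\end{proof}

\end{document}
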